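# Exponential-algebraic closedness for two equations, and in dimension three

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Zilber's Exponential-Algebraic Closedness conjecture for varieties $V\subset\mathbb C^n\times(\mathbb C^*)^n$ whose general fibre over the additive projection has codimension at most two. This settles the conjecture when the projection has dimension at most two, and in full for $n\le 3$. When the projection is a curve, we show that the exponential points are Zariski dense in $V$. These results solve two problems raised by Mantova and Masser. We also prove density for new classes in every dimension.

## 1. Introduction

Write $T^n=(\mathbb C^*)^n$, and let $V\subset\mathbb C^n\times T^n$ be an irreducible closed subvariety, with coordinates $(z,w)$. An *exponential point* of $V$ is a point $(z,e^z)\in V$. The *base* $X$ is the Zariski closure of the projection of $V$ to $\mathbb C^n$. Put $d=\dim X$.

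For a saturated sublattice $M\subset\mathbb Z^n$, let $z_M$ and $w_M$ be the tuples $(m\cdot z)$ and $(w^m)$, with $m$ running through a basis of $M$. Let $T_M$ be the corresponding quotient torus, and let $V_M$ and $X_M$ be the closures of the images of $V$ and $X$ in these coordinates. We call $V$

- *additively free* if no $m\cdot z$ with $m\in\mathbb Z^n\setminus 0$ is constant on $V$;
- *free* if, in addition, no such $w^m$ is constant on $V$;
- *rotund* if $\dim V_M\ge\operatorname{rk}M$ for all $M$.

**Conjecture** (Zilber [Zi]). *Every free and rotund variety has an exponential point.*

Bays and Kirby [BK] showed that this implies quasiminimality of the complex exponential field. The conjecture is open; see [AG] and [As, §1]. The best previous results known to me are:

- $d=n$, with Zariski density (Brownawell–Masser [BM]; see also [AKM]);
- $d=1$, and hence $n\le2$ (Mantova–Masser [MM]);
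- $V=L\times W$ with $L$ linear (Gallinaro [Ga]).

Our starting point is Noguchi's value distribution theory of the curves $(e^f,f)$ [No]. He proves that such a curve meets a suitably big divisor in a set that is dense in one of its components. This concerns a single equation, as does the case $d=1$.

Mantova and Masser raise two problems in [MM, §1]. One is whether exponential points are dense in $V$ when $d=1$, which they leave open even for $n=2$. The other is the case $d=2$, $n=3$, which they illustrate by
$$e^x+e^{x^2-y^2}=x,\qquad e^y+e^{x^2-y^2}=-y.\tag{1.1}$$

Let $\widetilde V_M$ be the closure of the image of $V$ in $X\times T_M$, and let $\kappa(M)$ be its codimension there. Thus $\kappa=\kappa(\mathbb Z^n)$ is the number of exponential equations to be solved on $X$.

**Theorem A.** *Let $V$ be free and rotund, with $\kappa\le2$. Then $V$ has exponential points, and their projections are Zariski dense in $X$. In particular, Zilber's conjecture holds whenever $d\le 2$, and whenever $n\le3$.*

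For the last sentence, rotundity gives $\kappa\le d$, and $\kappa=d=n=3$ is covered by [BM].

**Theorem B.** *If $V$ is free, $\dim V\ge n$ and $d=1$, then the exponential points are Zariski dense in $V$.*

The *asymptotic cone* of $X$ is the cone over the intersection of $\overline X\subset\mathbb P^n$ with the hyperplane at infinity. If $C$ is one of its irreducible components, we say that $V$ is *rotund along $C$* when $\dim C_M\ge\kappa(M)$ for all $M$.

**Theorem C.** *Let $V$ be additively free, of dimension $n$, and rotund along $C$. Suppose that $d=2$, or that $d=n-1$, or that the real points of $C$ are Zariski dense in $C$. Then the exponential points are Zariski dense in $V$.*

Rotundity along $C$ is automatic if the general fibre has image of maximal possible dimension in every quotient torus. So Theorem C covers every additively free hypersurface base whose general fibres are curves not lying in cosets of proper subtori. This includes (1.1).

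**Theorem D.** *Let $X\subset\mathbb C^n$ be irreducible of positive dimension. For almost every $g\in GL_n(\mathbb C)$, every irreducible $V$ of dimension at least $n$ with base $gX$ has a Zariski dense set of exponential points.*

The full conjecture is not proved here, and Theorem A asserts density only in $X$.

Section 4 shows that solutions exist if the real part of $C$ meets the tropical fan of the fibres suitably. Section 5 verifies this condition; for surfaces the key is a bounded superharmonic function on the curve at infinity. When no component $C$ is suitable, one equation grows more slowly than the other, and Section 6 applies a Nevanlinna-type argument on its solution curve. The strategy of degenerating and then lifting an isolated solution follows [AKM, Ga]. The Wronskian estimate is classical, and §3 uses the Pila–Zannier method.

## 2. Conventions and quoted results

"Very general" means outside a countable union of proper subvarieties. Functions are *independent* if they are $\mathbb Q$-linearly independent modulo constants.

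The function $\kappa(M)$ is increasing. By submodularity of transcendence degree,
$$\kappa(M+M')+\kappa(M\cap M')\ge\kappa(M)+\kappa(M'),\tag{2.1}$$
where sums of lattices are saturated. If $M\subset M'$ and $\kappa(M)=\kappa(M')$, then $\widetilde V_{M'}$ is the preimage of $\widetilde V_M$. Stabilizers refer to the action of the torus on $w$. Each component of a very general fibre $V_z$ has image of codimension $\kappa(M)$ in $T_M$, and has the same connected stabilizer as $V$.

**(Ax)** [Ax]. For independent analytic germs $f_1,\dots,f_r$,
$$\operatorname{trdeg}_{\mathbb C}\mathbb C(f,e^f)\ge r+\operatorname{rank}df.$$

**(AL)** Consequently, if the $f_j$ are algebraic functions on an irreducible variety $Y$, the Zariski closure of any germ of the graph of $e^f$ is $Y\times cH$. Here $H$ is the subtorus annihilated by $\{m: m\cdot f\text{ is constant}\}$.

**(Ga)** Let $L\subset\mathbb C^r$ be a linear subspace contained in no rational hyperplane. Let $W\subset T^r$ be nonempty, smooth and Zariski locally closed, with tangent spaces complementary to $L$. Then $\exp(L)\cap W\ne\emptyset$. This is [Ga, Theorem 8.8], applied to the additively free rotund variety $(L\times\mathbb C)\times\{(w,f(w))\}$, where $f$ vanishes on $\overline W\setminus W$.

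**(HP)** [HP, Corollary 7.2]. Let $\mathcal Z\subset\mathbb R^a\times\mathbb R^b$ be definable in $\mathbb R_{\mathrm{an},\exp}$. Suppose it contains no definable analytic path with semialgebraic first component and nonconstant second component. Then, for every $\eta>0$, its points with integral first component of size at most $r$ have $O(r^\eta)$ distinct second components.

**(Tr)** [MS, Chapter 3]. Let $W$ be a pure $k$-dimensional subvariety of a torus over the field of convergent Puiseux series in $t$. Its tropicalization is a rational polyhedral complex of pure dimension $k$, balanced with positive weights. Its rational points are the $\gamma$ for which $W$ has a point with $|w_i|\asymp |t|^{-\gamma_i}$. Its recession fan is the *tropical fan* of $W$, that is, the tropicalization for the trivial valuation.

Tropical fans commute with projections and are generically constant in algebraic families. The fan of the intersection with a general coset of a subtorus is the stable intersection with the corresponding subspace $N$. This is the union of the sets $\tau\cap N$ over the cones $\tau$ which, together with $N$, span the whole space.

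We also use that a limit of Chow forms is a Chow form, and that the cycles then converge both as sets and as currents.

## 3. One equation on a curve

Let $U\subset\mathbb C^a$ be a smooth closed variety with a nowhere vanishing regular vector field $\partial$. For regular functions $c_i,g_i$, put
$$F=\sum_{i=1}^Jc_ie^{g_i},\qquad h=\max_i\operatorname{Re}g_i,\qquad D=\det\big((\partial+\partial g_i)^{j}c_i\big)_{1\le i\le J,\ 0\le j<J}.$$
The Wronskian of the terms of $F$ is $D\exp\sum g_i$. Put $\rho(p)=\log(2+|p|)$.

**Lemma 3.1.** *Suppose $D$ vanishes nowhere. For every large fixed $N$, the flow line through any $p\in U$ is defined for complex times $|\tau|\le e^{-N\rho(p)}$. On this disc:*

1. *$\log|F|\le h(p)+O(\rho(p))$, and $\log|F|\ge h(p)-O(\rho(p))$ at some point of the disc of half the radius;*
2. *the zeros of $F$ have multiplicity less than $J$;*
3. *if $F$ has no zero, then $\log|F(p)|\ge h(p)-O(\rho(p))$.*

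*Proof.* All the data are polynomial. So for large $N$ the flow stays within distance $1$ of $p$, and each $g_i$ changes by at most $1$. This gives the upper bound.

By Cramer's rule, each $e^{g_i}$ is a combination of $F,\dots,\partial^{J-1}F$ with regular coefficients. This gives (2), and Cauchy's estimates give the rest of (1). For (3), apply Harnack's inequality to the upper bound minus $\log|F|$. ∎

**Lemma 3.2.** *Let $c_i\neq0$ and $g_i$ be rational functions on an irreducible curve, with $J\ge2$ and $g_i-g_j$ nonconstant for $i\ne j$. Let $t$ be a local parameter at a place where the largest pole order $q$ of these differences is positive. Then $F$ has $\gg\varepsilon^{-q}$ distinct zeros in $\varepsilon/2<|t|<2\varepsilon$, for small $\varepsilon$.*

*Proof.* Assume $g_1=0$. By (AL) the terms of $F$ are linearly independent, so $D\not\equiv0$. Hence Lemma 3.1 applies after finitely many points are removed.

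Write $g_i=a_it^{-q}+\cdots$. On $1/2<|s|<2$, put
$$u_\varepsilon(s)=\varepsilon^q\log|F(\varepsilon s)|,\qquad h_0(s)=\max_i\operatorname{Re}(a_is^{-q}).$$
By (1), $u_\varepsilon\le h_0+o(1)$, and every $s$ is a limit of points $s_\varepsilon$ with $u_\varepsilon(s_\varepsilon)\to h_0(s)$. Compactness of subharmonic functions and Hartogs' lemma give $u_\varepsilon\to h_0$ in $L^1_{\rm loc}$.

The $a_i$ are not all equal, so $h_0$ is not harmonic. Take Laplacians and use (2). ∎

For the rest of this section, $X$ is an irreducible affine curve with independent regular functions $z_1,\dots,z_n$. A *solution* in $Z\subset X\times T^n$ is a point $(x,e^{z(x)})\in Z$. Its *size* is $|z(x)|$.

**Lemma 3.3.** *Let $Z$ be Zariski locally closed, of dimension less than $n$. Suppose that $w_M$ is constant on every coset $wH$ of a subtorus with $(x,w)\in Z$ and $\{x\}\times wH\subset\overline Z$. Then the solutions in $Z$ of size at most $r$ give $O(r^\eta)$ values of $w_M$, for every $\eta>0$.*

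*Proof.* Apply (HP) to
$$\{(\lambda,w_M):\ \lambda\in\mathbb R^n,\ (x,w)\in Z,\ z(x)=\log w+2\pi i\lambda\},$$
with the principal logarithm. If the conclusion fails, definable choice gives an analytic path $(x,w,\lambda)$ with $w_M$ nonconstant and $\operatorname{trdeg}\mathbb C(\lambda)\le1$.

If $x$ is constant, then $\log w$ lies on an algebraic curve. By (AL) the closure of the path $w$ is a coset, contrary to the hypothesis.

Suppose $x$ is not constant. We have
$$\operatorname{trdeg}\mathbb C(\log w,w)\le\operatorname{trdeg}\mathbb C(x,w,\lambda)\le n.$$
By (Ax), some $m\cdot\log w$ with $m\neq0$ is constant. Then $2\pi i\,m\cdot\lambda$ differs by a constant from the nonconstant function $m\cdot z$. So $\lambda$, and hence $\log w$, is algebraic over $\mathbb C(X)$. By (AL) the closure of $(x,w)$ is $X\times cH$, again contrary to the hypothesis. ∎

We need two further facts.

**(a)** If $n\ge2$, each value of $e^z$ is taken at $O(r^{1/2+\eta})$ points of size at most $r$. Indeed, $(z_1,z_2)$ then lies in a translate of $2\pi i\mathbb Z^2$ and on a fixed irreducible plane curve. If this curve is a line, independence allows at most one such point. Otherwise the uniform bound of Bombieri and Pila [BP] applies.

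**(b)** If an irreducible $Z\subset X\times T^n$ has finite stabilizer, the positive-dimensional cosets in its fibres lie in a proper closed subset $Z^{\rm cos}$. Indeed, the maximal cosets involve only finitely many subtori $H$ [BZ]. For each of them, $\{x\}\times wH\subset Z$ is a proper closed condition.

**Lemma 3.4.** *A closed $Z\subset X\times T^n$ of dimension less than $n$ has $O(r^{1/2+\eta})$ solutions of size at most $r$.*

*Proof.* We use induction on $\dim Z$, and may assume that $Z$ is irreducible and dominates $X$. It is the preimage of some $\widetilde Z\subset X\times T_M$ with finite stabilizer. Since $1\le\dim\widetilde Z<\operatorname{rk}M$, we have $\operatorname{rk}M\ge2$. Induction handles the preimage of $\widetilde Z^{\rm cos}$. Lemma 3.3 and (a), applied to $z_M$, handle its complement. ∎

**Proposition 3.5.** *Let $Z\subset X\times T^n$ be an irreducible hypersurface dominating $X$. Suppose that $Z$ has finite stabilizer, or that no nontrivial monomial in $w$ is constant on $Z$. Then the solutions are Zariski dense in $Z$.*

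*Proof.* Over a dense open subset of $X$, write $Z=\{\sum c_\alpha w^\alpha=0\}$ with all $c_\alpha\ne0$. Let $M$ be the saturated lattice spanned by the differences of the exponents. Then $Z$ is the preimage of a hypersurface $\widetilde Z\subset X\times T_M$ with finite stabilizer.

For large $R$, Lemma 3.2 gives $\gg R$ solutions with $|z_M|=O(R)$ and $|z|\le R^{O(1)}$. If $M=\mathbb Z^n$, Lemma 3.4 finishes the proof.

Otherwise, Lemma 3.4 shows that $\gg R$ of these solutions project outside $\widetilde Z^{\rm cos}$. Each value of $w_M$ occurs $O(R^{1/2+\eta})$ times. This follows from (a) if $\operatorname{rk}M\ge2$. If $\operatorname{rk}M=1$, it holds because $w_M$ is nonconstant on the curve $\widetilde Z$.

So at least $R^{1/3}$ values of $w_M$ occur. If all solutions lay in a proper closed $Z'\subset Z$, this would contradict Lemma 3.3 for $Z'$ minus the preimage of $\widetilde Z^{\rm cos}$. ∎

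**Proof of Theorem B.** Either $V$ is a hypersurface in $X\times T^n$ and Proposition 3.5 applies, or $V=X\times T^n$ and (AL) applies. ∎

## 4. A criterion at infinity

Assume $\dim V=n$ and $d\ge1$. The general fibre $V_z$ has dimension $k=n-d$; let $\Sigma$ be its tropical fan. For a polyhedron $P$, let $\langle P\rangle$ be the real vector space parallel to it, and $P_{\mathbb C}$ the complexification of that space. Consider the following condition on a component $C$ of the asymptotic cone.

**(T)** *There are a maximal cone $\sigma$ of $\Sigma$ and a nonempty real-analytic submanifold $S\subset C_{\rm reg}$ of dimension $d$ such that $\operatorname{Re}S\subset\sigma$ and $T_zC\oplus\sigma_{\mathbb C}=\mathbb C^n$ for all $z\in S$.*

Projection along $\sigma_{\mathbb C}$ identifies $(C,S)$ locally with $(\mathbb C^d,i\mathbb R^d)$. So a nonzero holomorphic function vanishes only on a null subset of $S$.

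**Theorem 4.1.** *If $V$ is additively free and (T) holds, the exponential points are Zariski dense in $V$.*

**Lemma 4.2.** *Let $E\subset\Lambda\subset\mathbb R^n$ be subspaces, with $E$ rational and $\dim\Lambda-\dim E=n-k$. Take a positively weighted balanced rational complex of pure dimension $k$ whose cells are $E$-invariant. Call a $k$-cell $P$ good if $\langle P\rangle+\Lambda=\mathbb R^n$, and let $G$ be the union of the good cells. Then there is $K$ such that, for all $g\in G$ and $\xi\in\mathbb R^n$, some $g'\in G$ satisfies*
$$g'-g-\xi\in\Lambda,\qquad |g'-g|\le K|\xi|.$$
*The same $K$ works for all dilates of $G$.*

*Proof.* Work modulo $E$. The projection $p$ to $\mathbb R^n/\Lambda$ is then injective exactly on the good $k$-cells.

In the star of a point of $G$, count the preimages of a general point under $p$, weighting a cone by its weight times $|\det p|$. By balancing this number is constant, and it is positive. So the good cones of the star map onto $\mathbb R^n/\Lambda$.

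We can therefore lift the segment $p(g)+[0,1]p(\xi)$ along good cells, with speed at most $K|\xi|$. The lift continues to the endpoint because $G$ is closed. ∎

**Proof of Theorem 4.1.**

*Step 0: it suffices to find one point.* Let $f$ be a nonzero regular function on $V$, and put
$$V^+=\{(z,\zeta,w,f(z,w)):(z,w)\in V,\ f(z,w)\ne0,\ \zeta\in\mathbb C\}.$$
This variety is additively free, with base $X\times\mathbb C$. Its fan projects onto $\Sigma$, so $\sigma$ is covered by the images of finitely many $k$-cones that map injectively into $\langle\sigma\rangle$.

After shrinking $S$, one such cone $\sigma^+$ has image containing $\operatorname{Re}S$. Then
$$\{(z,\zeta):z\in S,\ \operatorname{Re}(z,\zeta)\in\sigma^+\}$$
verifies (T) for $V^+$. An exponential point of $V^+$ gives one of $V$ with $f\ne0$.

*Step 1: removing bounded exponents.* Work at a general point of a divisor above $\mathbb P(C)$ in the normalization of $\overline X$. There are local coordinates $(t,y)$ in which
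$$z=t^{-q}(c(y)+O(t)),$$
and $\varphi(s,y)=s^{-q}c(y)$ is a local biholomorphism into $C$. Choosing the point suitably and shrinking $S$, we regard $S$ as a connected submanifold of $(s,y)$-space.

The $m\in\mathbb Z^n$ for which $m\cdot z$ is holomorphic along $t=0$ form a saturated lattice. After a change of coordinates in $GL_n(\mathbb Z)$, we have $z=(z',z'')$ with $z'\in\mathbb C^{n'}$, where $z''$ is holomorphic and every nonzero integer combination of $z'$ has a pole. Thus $C\subset\mathbb C^{n'}\times0$.

By (T), $\langle\sigma\rangle+\mathbb R^{n'}=\mathbb R^n$. Hence $V\to X\times T^{n-n'}$ is dominant. Over some principal open set $\{Q\ne0\}$, its fibres have pure dimension $k'=n'-d$ and a constant tropical fan $\Sigma'$. Their closures in $\mathbb P^{n'}$ have Chow forms with regular coefficients.

Let $W_{t,y}\subset T^{n'}$ be the fibre over $(z(t,y),e^{z''(t,y)})$. We must solve
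$$e^{z'(t,y)}\in W_{t,y}.$$
Under this substitution, $Q$ and the Chow coefficients become meromorphic in $(t,y)$. By (AL) and additive freeness, $Q$ does not vanish identically.

*Step 2: a base point.* Choose $x_0=(s_0,y_0)\in S$ outside a suitable null set, so that:

- $Q$ and each nonzero Chow coefficient is a power of $t$ times a unit at $(0,y_0)$;
- for each $m\in\mathbb Z^{n'}\setminus0$, the leading coefficient in $t$ of $m\cdot z'$ is nonzero at $y_0$;
- each rational linear form vanishing at $v=\operatorname{Re}\varphi(x_0)$ vanishes on $\operatorname{Re}\varphi(S)$.

Rescale $t$ so that $s_0=1$. Differentials below are taken at $x_0$.

Let $E$ be the smallest rational subspace containing $v$. Put $L=d\varphi(\mathbb C^d)$ and $\Lambda=E+\operatorname{Re}L\subset\mathbb R^{n'}$. We have $\operatorname{Re}d\varphi(T_{x_0}S)\subset E$, and $T_{x_0}S$ spans $\mathbb C^d$ over $\mathbb C$. So $\dim\Lambda\le d+\dim E$. Since $E\subset\langle\sigma\rangle$, we also have $L\cap E_{\mathbb C}=0$. Therefore
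$$\Lambda_{\mathbb C}=L\oplus E_{\mathbb C}.\tag{4.1}$$

*Step 3: a good cell.* Apply Lemma 4.2 to the star of $\Sigma$ at $v$, in which $\sigma$ is good. For each small $\xi\in\mathbb R^{n'}$ we get a small $g'\in\xi+\Lambda$ such that $v+g'$ lies in a cone $\tau$ with $\langle\tau\rangle+\Lambda=\mathbb R^n$. By (Tr), $v+g'\in\Sigma'$. So $\Sigma'$ has a maximal cone $\sigma'\ni v$ with $\langle\sigma'\rangle+\Lambda=\mathbb R^{n'}$.

Let $\Delta$ be the tropicalization of $W_{t,y_0}$ over the Puiseux field. Call a $k'$-cell $P$ of $\Delta$ *good* if its recession cone contains $v$ and $\langle P\rangle+\Lambda=\mathbb R^{n'}$. Good cells exist, because $\Delta$ has recession fan $\Sigma'$. For a good cell, $E\subset\langle P\rangle$, so (4.1) gives
$$P_{\mathbb C}\oplus L=\mathbb C^{n'}.\tag{4.2}$$

If a cell $P=\{\gamma: a_i\cdot\gamma\le b_i\}$ has $v$ in its recession cone, define $P^v$ by keeping only the inequalities with $a_i\cdot v=0$. The $P^v$ are $E$-invariant. They form a balanced complex, since on any bounded set they agree with $\Delta-rv$ for large $r$. Let $G$ be the union of the $P^v$ with $P$ good.

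*Step 4: solving for the real parts.* For small $\varepsilon>0$ and $x=(s,y)$, put
$$R=\varepsilon^{-q},\quad \ell=\log(1/\varepsilon),\quad z_\varepsilon(x)=z'(\varepsilon s,y),\quad \mathcal S_\varepsilon=\{x:\operatorname{Re}z_\varepsilon(x)\in\ell G\}.$$
The maps $f_\varepsilon=R^{-1}\operatorname{Re}z_\varepsilon$ converge to $\operatorname{Re}\varphi$ in $C^1$ near $x_0$.

Let $x$ be near $x_0$ and $g\in\ell R^{-1}G$, with $\xi=f_\varepsilon(x)-g$ small. Lemma 4.2 and $E$-invariance give $g'\in\ell R^{-1}G$ and $h=O(|\xi|)$ with
$$g'-g-\xi=\operatorname{Re}d\varphi(h).$$
Then $|f_\varepsilon(x+h)-g'|\le|\xi|/2$. Iterating, we find a point of $\mathcal S_\varepsilon$ within $O(|\xi|)$ of $x$. This has two consequences.

(i) There are $x_\varepsilon\in\mathcal S_\varepsilon$ tending to $x_0$. Indeed, $v\in E$ is within $O(\ell/R)$ of $\ell R^{-1}G$.

(ii) Given such $x_\varepsilon$, and $h_\varepsilon\to0$ in $T_{x_0}S$, the set $\mathcal S_\varepsilon$ contains a point $x_\varepsilon+h_\varepsilon+o(|h_\varepsilon|)$. Indeed, $\operatorname{Re}d\varphi(h_\varepsilon)\in E$.

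*Step 5: the possible limits.* Decompose the Chow form of $W_{t,y}$ into nonzero weight components $\mathrm{Ch}_\alpha$, so that $a^{-1}W_{t,y}$ has Chow form $\sum a^\alpha\mathrm{Ch}_\alpha$. By Step 2,
$$\mathrm{Ch}_\alpha(\varepsilon s,y)=\varepsilon^{\nu_\alpha}(b_\alpha+o(1)),\qquad b_\alpha\ne0,\tag{4.3}$$
as $\varepsilon\to0$ and $(s,y)\to x_0$.

Let $A(\gamma)$ be the set of $\alpha$ maximizing $\alpha\cdot\gamma-\nu_\alpha$. For $A=A(\gamma)$, the sum $\sum_{\alpha\in A}b_\alpha$ is the Chow form of $\lim\varepsilon^\gamma W_{\varepsilon,y_0}$. Let $W_A$ be the part of this limit lying in $T^{n'}$. It is invariant under
$$H_A=\{u:u^\alpha=u^\beta\text{ for all }\alpha,\beta\in A\}.$$
Let $\mathcal A$ be the finite set of all $A(\gamma)$ with $\gamma$ in a good cell. Let $W_A^\circ$ be the set of smooth points of $W_A$ with tangent space complementary to $L$.

We claim that $W_A^\circ\ne\emptyset$ for $A\in\mathcal A$. Write $A=A(\gamma)$ with $\gamma$ in a good cell $P$. Take a general rational $\gamma'\in P$ near $\gamma$, and put $A'=A(\gamma')$.

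By (Tr), $W_{A'}$ is nonempty. Since $A(\cdot)$ is constant near $\gamma'$ in $P$, the variety $W_{A'}$ is a union of cosets of $\exp P_{\mathbb C}$. By (4.2), the invariant $k'$-form with kernel $L$ is nonzero on it. But $A'$ consists of the $\alpha\in A$ maximizing $\alpha\cdot(\gamma'-\gamma)$, so $W_{A'}$ is a limit of translates of $W_A$. Hence that form does not vanish identically on $W_A$, proving the claim.

Let $B$ be the Zariski closure of $\exp L$. The map $W_A^\circ\to T^{n'}/B$ is a submersion, and its fibres have tangent spaces complementary to $L$ in $\operatorname{Lie}B$. Applying (Ga) to translates of these fibres gives
$$\exp(L)\,W_A^\circ=B\,W_A^\circ.$$
This set is nonempty, Zariski open and $H_A$-invariant. So there is a nonzero Laurent polynomial $G_A$ in the characters $w^{\alpha-\beta}$, $\alpha,\beta\in A$, such that
$$G_A(c)\ne0\ \Longrightarrow\ \exp(L)\cap c^{-1}W_A^\circ\ne\emptyset.\tag{4.4}$$

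*Step 6: avoiding the exceptional limits.* Fix $\gamma_A$ with $A(\gamma_A)=A$, and put $a_\varepsilon=\exp z_\varepsilon(x_\varepsilon)$. Say that a finite sum *does not cancel* along a sequence $\varepsilon\to0$ if its modulus is $\gg$ that of its largest term. We now adjust $x_\varepsilon\in\mathcal S_\varepsilon$ so that none of the sums $G_A(\varepsilon^{\gamma_A}a_\varepsilon)$, $A\in\mathcal A$, cancels.

Choose a basis of $\mathbb Z^{n'}$ adapted to the filtration by pole order. This splits $z'$ into blocks $z^{(1)},\dots,z^{(p)}$. Every nonzero integer combination in block $j$ has pole order $q_j$, where $0<q_1<\dots<q_p=q$. Let $\varphi_j=\lim\varepsilon^{q_j}z_\varepsilon^{(j)}$. By Step 2, $m\cdot d\varphi_j\ne0$ for every integer vector $m\ne0$.

A *$j$-part* of one of our sums is the coefficient of a monomial in the blocks after the $j$th. The $0$-parts are single terms. Suppose that no $(j-1)$-part cancels. For fixed $h\in T_{x_0}S$, use (ii) to replace $x_\varepsilon$ by
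$$x_\varepsilon+\varepsilon^{q_j}(h+o(1)).$$
The earlier blocks change by $o(1)$, and block $j$ changes by $d\varphi_j(h)+o(1)$.

Divide each new $j$-part by its largest term at the old point. Along a subsequence independent of $h$, the quotient tends to a sum
$$\sum_m\lambda_m\exp(m\cdot d\varphi_j(h))$$
whose coefficients are not all zero. Its exponents are distinct linear forms on $T_{x_0}S$. So some $h$ makes all these limits nonzero, and then no $j$-part cancels. Induction up to $j=p$ completes the adjustment.

*Step 7: passing to the limit.* The vector
$$\gamma_\varepsilon=\ell^{-1}\operatorname{Re}z_\varepsilon(x_\varepsilon)=R\ell^{-1}(v+o(1))$$
lies in some $P^v$ with $P$ good, and hence in $P$ for small $\varepsilon$. Pass to a subsequence on which $P$ is fixed and the ratio of each
$$|a_\varepsilon^\alpha|\varepsilon^{\nu_\alpha}=\exp\big(\ell(\alpha\cdot\gamma_\varepsilon-\nu_\alpha)\big)$$
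to the largest of these numbers converges. Let $A$ be the set of $\alpha$ with nonzero limit.

Consider the linear system requiring $\gamma\in P$ and equality of all $\alpha\cdot\gamma-\nu_\alpha$ for $\alpha\in A$. The vector $\gamma_\varepsilon$ satisfies it up to $O(1/\ell)$. By Farkas' lemma and Hoffman's error bound, it has a solution $\gamma$ within $O(1/\ell)$ of $\gamma_\varepsilon$. There the other $\alpha$ still give smaller values. So $A=A(\gamma)\in\mathcal A$.

Along a further subsequence, there is $c\in T^{n'}$ with
$$(\varepsilon^{\gamma_A}a_\varepsilon)^{\alpha-\beta}\to c^{\alpha-\beta}\qquad(\alpha,\beta\in A).$$
Step 6 gives $G_A(c)\ne0$. By (4.4), $\exp d\varphi(h_0)\in c^{-1}W_A^\circ$ for some $h_0\in\mathbb C^d$.

For $h$ in a ball about $h_0$, write $(s,y)=x_\varepsilon+h/R$, and put
$$\mathcal W_\varepsilon=\{(h,w):w\in a_\varepsilon^{-1}W_{\varepsilon s,y}\}.$$
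These analytic sets have pure dimension $n'$. By (4.3) they converge to the product of the ball with $c^{-1}W_A$. The maps
$$\delta_\varepsilon(h,w)=a_\varepsilon w\exp(-z_\varepsilon(x_\varepsilon+h/R))$$
converge to $w\exp(-d\varphi(h))$. On the limit set, this map has $(h_0,\exp d\varphi(h_0))$ as an isolated preimage of $1$.

Take a small ball about that point. For small $\varepsilon$, the restriction of $\delta_\varepsilon$ to the part of $\mathcal W_\varepsilon$ in this ball is proper, with nonempty source, over a fixed ball about $1$. Its fibres are compact analytic sets, hence finite. By Remmert's theorem and equality of dimensions, it is onto. A preimage of $1$ is the required solution. ∎

## 5. Verifying the criterion

Keep the notation of §4. Call a maximal cone $\sigma$ *dominant* if $T_zC\oplus\sigma_{\mathbb C}=\mathbb C^n$ for general $z\in C$.

**Lemma 5.1.** *If $V$ is rotund along $C$, some cone is dominant.*

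*Proof.* Assume $k>0$. Let $L$ be the tangent space at a very general point of $C$, so that $\dim L_M=\dim C_M$ for all $M$. Let $W$ be a component of a very general fibre, and $\theta$ an invariant $k$-form with kernel $L$.

Suppose $\theta|_W=0$. Then the local map $\log\colon W\to\mathbb C^n/L$ has fibres of dimension $j\ge1$. Take the fibre through a very general $w$. Let $wB$ be the smallest coset containing it, and $M$ the annihilator of $B$. By (Ax),
$$\dim B+j\le\dim(L\cap\operatorname{Lie}B)+\dim_w(W\cap wB)=\dim B+\kappa(M)-\dim L_M.$$
This contradicts rotundity along $C$. So $\theta|_W\ne0$.

We now use [De]. Logarithmic forms inject into cohomology, so $\theta$ has nonzero class in $H^k(W_{\rm reg})$. This class comes from $H^k(T^n)$, which is pure of weight $2k$. By strictness it is nonzero in $\mathrm{Gr}^W_{2k}$. So $\theta$ has a nonzero $k$-fold residue at a point of a normal crossings compactification.

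At that point, $w$ is a unit times $\prod t_i^{-v_i}$, and the residue is $\pm\theta(v_1,\dots,v_k)$. The $v_i$ therefore span a $k$-dimensional cone in the support of $\Sigma$ whose complex span is complementary to $L$. ∎

Let $\psi\ge0$ be a smooth compactly supported function on $\mathbb R^n$. For each maximal cone $\sigma$, of weight $m_\sigma$, let $\omega_\sigma$ be a primitive integral $d$-form with kernel $\langle\sigma\rangle$. Using lattice measure, put
$$f_\sigma(x)=m_\sigma\int_\sigma\psi(x-\gamma)\,d\gamma.$$
Orient $\sigma$ by $\omega_\sigma$. Balancing says that $\sum m_\sigma\omega_\sigma(b)[\sigma]$ is a closed current for each $b\in\bigwedge^d\mathbb C^n$. Convolving with $\psi$, we obtain
$$d\Big(\sum_\sigma f_\sigma\,\omega_\sigma(b)\,\omega_\sigma\Big)=0.\tag{5.1}$$

**Proposition 5.2.** *If $d=2$ and some cone is dominant, then (T) holds.*

*Proof.* Let $\Gamma$ be the normalization of the projective curve $\mathbb P(C)$, and $z(s)\in C\setminus0$ a local holomorphic lift. Put
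$$x(t,s)=\operatorname{Re}(tz(s)),\qquad A_\sigma=\omega_\sigma(z,\bar z),\qquad B_\sigma=\omega_\sigma(z,\partial_sz).$$
The function $A_\sigma$ is purely imaginary, and $\sigma$ is dominant exactly when $B_\sigma\not\equiv0$. If $A_\sigma\equiv0$, the image of $C$ modulo $\sigma_{\mathbb C}$ lies in a line defined over $\mathbb R$, so $x^*\omega_\sigma=0$. Discard these cones.

Call $s$ *bad* if $x(t,s)$ lies in a remaining cone for some $t\ne0$. For a remaining nondominant cone, the image of $C$ is a nonreal line, so that cone produces only finitely many bad points.

If there are infinitely many bad points, then for some dominant $\sigma$ the semialgebraic real cone $\{z\in C:\operatorname{Re}z\in\sigma\}$ meets infinitely many lines of $C$ away from $0$. Remove the finitely many lines on which $C$ is singular or transversality fails. What remains has dimension at least $2$, giving (T).

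Suppose instead that the bad set is finite. Away from it, the functions $f_\sigma(x(t,s))$ have locally uniformly compact support in $t$. Thus
$$u(s)=\int_{\mathbb C}\sum_\sigma f_\sigma(x)\,|t|^2|A_\sigma|^2\,d\mathrm{area}(t)$$
is smooth there. It does not depend on the lift $z(s)$.

We compute two derivatives of $u$, omitting the index $\sigma$. The form $\beta=4x^*\omega$ has coefficients
$$\beta_{t\bar t}=A,\quad\beta_{ts}=tB,\quad\beta_{\bar ts}=-tA_s,\quad\beta_{t\bar s}=\bar tA_{\bar s},\quad\beta_{\bar t\bar s}=\bar t\bar B.$$
Let $b(t,s)$ be a smooth bivector-valued function and $g=\omega(b)$. By (5.1) and integration by parts in $t$, for $\xi=s$ or $\bar s$,
$$\partial_\xi\int\sum fg\beta_{t\bar t}=\int\sum f\,(g_\xi\beta_{t\bar t}+g_t\beta_{\bar t\xi}-g_{\bar t}\beta_{t\xi}).$$
Apply this first to $g=|t|^2A$ with $\xi=s$, and then to $g=t^2B$ with $\xi=\bar s$. We get
$$u_s=\int\sum f\,t^2AB,\qquad u_{s\bar s}=2\int\sum f\,|t|^2|B|^2.$$
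By Cauchy–Schwarz, $2|u_s|^2\le u\,u_{s\bar s}$.

Hence $1/(1+u)$ is a bounded superharmonic function on a compact Riemann surface with finitely many punctures. It is constant, so $u_{s\bar s}=0$. This is impossible when some $B_\sigma\not\equiv0$ and $\psi$ is positive on a large enough ball. ∎

**Proof of Theorem C.** Lemma 5.1 gives a dominant cone $\sigma$. By Theorem 4.1 it suffices to verify (T).

For $d=2$, use Proposition 5.2.

If the real points of $C$ are dense, take for $S$ a piece of $iC(\mathbb R)$ near a general point. Then $\operatorname{Re}S=0\in\sigma$.

If $d=n-1$, then $\sigma$ is a ray. The map $C\to\mathbb C^n/\sigma_{\mathbb C}$ is dominant, so a small open subset of $i\mathbb R^{n-1}$ lifts to a manifold $S$ in its étale locus. We have $\operatorname{Re}S\subset\sigma\cup-\sigma$. Shrink $S$ and, if necessary, replace it by $-S$. ∎

**Proof of Theorem D.** The variety $V$ is the closure of the union of its $n$-dimensional subvarieties dominating the base. So we may assume $\dim V=n$. There are only countably many possible weighted fans, so we may fix $\Sigma$. Fix a component $C$ of the asymptotic cone of $X$. For almost all $g$, the base $gX$ is additively free and some cone is dominant for $gC$.

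For such $g$, we claim that $gC\setminus0$ contains a point with real part in $\Sigma$. Write $z=x+iy$, and consider
$$\Theta=\sum_\sigma f_\sigma(x)\,\omega_\sigma(dx)\wedge\omega_\sigma(dy).$$
Up to a common sign, the terms are nonnegative multiples of pullbacks of volume forms on the spaces $\mathbb C^n/\sigma_{\mathbb C}$. So $\Theta$ has constant sign on $gC$, and it is nonzero there for suitable $\psi$.

By (5.1), $\Theta=\sum_I\alpha_I(x)\wedge dy_I$ with each $\alpha_I$ closed. Hence $\Theta$ has a primitive supported where $x$ is within bounded distance of $\Sigma$. If the claim failed, this primitive would have compact support on $gC$, contradicting Stokes' theorem.

Now consider the semialgebraic set
$$\mathcal P=\{(g,z)\in GL_n(\mathbb C)\times(C\setminus0):\operatorname{Re}gz\in\Sigma\}.$$
It has real dimension $2n^2+d$ at every point. Let $\mathcal P'$ be the subset where $z$ is singular, or where some maximal cone $\sigma\ni\operatorname{Re}gz$ has $\sigma_{\mathbb C}\cap gT_zC\ne0$.

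For fixed smooth $z$, the last condition is a proper algebraic condition on the real vector space $\{g:\operatorname{Re}gz\in\langle\sigma\rangle\}$. So $\dim\mathcal P'<\dim\mathcal P$. By the claim and semialgebraic triviality, for almost all $g$ the fibre of $\mathcal P$ has dimension $d$ and that of $\mathcal P'$ has smaller dimension. This gives (T), and Theorem 4.1 applies. ∎

## 6. Two equations

**Proposition 6.1.** *Let $V$ be free, with finite stabilizer and $d=\kappa=2$. Then the projections of its exponential points are Zariski dense in $X$.*

*Proof.* By Theorem C, we may assume that $V$ is not rotund along any component $C$ of the asymptotic cone.

*The slow equation.* Finiteness of the stabilizer gives $\kappa(M)\le1$ for $M\ne\mathbb Z^n$. So for each $C$ there is $M$ with $\kappa(M)=1$ and $z_M=0$ on $C$. Choose it minimal.

If two components share a line, their lattices satisfy $M+M'\ne\mathbb Z^n$. By (2.1), $\kappa(M\cap M')=1$, so $M=M'$. A hyperplane section of an irreducible projective surface is connected. Hence one $M$ works for all components.

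Choose coordinates $z=(z',z'')$ with $z''=z_M\in\mathbb C^m$. Then
$$|z''|=o(|z|)\quad\text{as }|z|\to\infty\text{ on }X.\tag{6.1}$$
The variety $V_1=\widetilde V_M$ is a hypersurface in $X\times T^m$, of dimension $m+1$. It has finite stabilizer, by minimality of $M$.

Over a smooth principal open subset $U=\{Q\ne0\}$ of $V_1$, the variety $V$ is given by one equation $\sum c_\alpha(w')^\alpha=0$ with unit coefficients. Its exponents affinely span $\mathbb R^{n-m}$, because $V$ has finite stabilizer. We may assume that $U$ avoids the preimage of any given proper closed subset of $X$.

The $m$ forms $dw''_j/w''_j-dz''_j$ are generically linearly independent on $V_1$. Otherwise $V_1$ would contain a two-dimensional piece of a graph $w''=ae^{z''}$ over $X$, contradicting (AL). After shrinking $U$, their common kernel is spanned by a nowhere vanishing regular vector field $\partial$. Define $D$ as in §3 for
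$$F=\sum c_\alpha e^{\alpha\cdot z'}.$$

*Case 1: $D\not\equiv0$.* Shrink $U$ so that $D$ is a unit. Apply Proposition 3.5 to a component of $V_1$ over a very general curve in $X$. It gives a point $p_0\in U$ with $w''=e^{z''}$.

Let $Y$ be the component through $p_0$ of the smooth curve $U\cap\{w''=e^{z''}\}$. It is tangent to $\partial$. Let $\overline Y$ be the normalization of its analytic closure in $V_1$. The map $z\colon\overline Y\to\mathbb C^n$ is proper. It suffices to show that $F$ has a zero on $Y$. Suppose it has none.

On $Y\cap\{|z|\le r\}$, (6.1) gives
$$\log|Q|\le o(r),\qquad \rho\le o(r)-\log|Q|.$$
Let $\alpha_0$ be interior to the convex hull of the exponents. By Lemma 3.1(3) and (6.1), there are constants $K,c>0$ such that
$$u:=K\log|Q|-\log|F|+\alpha_0\cdot\operatorname{Re}z'\ \le\ -c|\operatorname{Re}z|+o(r)\tag{6.2}$$
on this set. The function $u$ is harmonic on $Y$ and locally bounded above on $\overline Y$. So it extends subharmonically to $\overline Y$.

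Let $\mu_r$ be harmonic measure from $p_0$ on the boundary of $\{|z|<r\}\subset\overline Y$. The function
$$\operatorname{Re}\sum z_j^2=2|\operatorname{Re}z|^2-|z|^2$$
is harmonic. Hence $\int|\operatorname{Re}z|^2d\mu_r=r^2/2+O(1)$, and so $\int|\operatorname{Re}z|\,d\mu_r\ge r/2-o(1)$. Integrating (6.2) gives
$$u(p_0)\le-cr/2+o(r),$$
which is impossible for large $r$.

*Case 2: $D\equiv0$.* Put $N=\{\nu\in\mathbb Z^n:\partial(\nu\cdot z)=0\}$. This is a proper saturated sublattice. Take a germ $Y$ of a flow line through a very general point of $U$. On it, $w''=ae^{z''}$ for a constant $a$, and $\nu\cdot z$ is constant exactly when $\nu\in N$.

Suppose $N=0$. Then (Ax) gives $\operatorname{trdeg}\mathbb C(z,e^z)\ge n+1$ on $Y$. Since $\dim V_1=m+1$, the components of $e^{z'}$ are algebraically independent over $\mathbb C(z,w'')$. The terms of $F$ are then linearly independent on $Y$, contradicting $D\equiv0$.

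So $N\ne0$. It follows that $X_N$ is a curve, and that $Y$ projects into a component $X'$ of a fibre of $X\to X_N$. By (AL), the Zariski closure of $Y$ is $X'\times cH$, where $H\subset T^m$ is annihilated by $M\cap N$. As the starting point was very general, $H$ stabilizes $V_1$. Thus $H$ is trivial, $M\subset N$, and $V_1$ is swept out by curves $X'\times\{w''\}$.

Since $\kappa(N)=\kappa(M)=1$, the variety $\widetilde V_N$ is the preimage of $V_1$. So the general fibres of $\widetilde V_N\to V_N$ are unions of curves $X'\times\{w_N\}$. Consequently $V_N$ has dimension $\operatorname{rk}N$. It is free and its base is a curve, so its exponential points are dense by Theorem B.

Over a dense open subset of $\widetilde V_N$, the variety $V$ is given by a Laurent polynomial $\sum d_\beta w^\beta$ in coordinates complementary to $w_N$. It has unit coefficients and at least two terms. Differences of distinct exponents do not lie in $N$, so the functions $(\beta-\beta')\cdot z$ are nonconstant on a general $X'$.

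Choose a sufficiently general exponential point of $V_N$, and apply Lemma 3.2 on a curve above it. This gives infinitely many exponential points of $V$, which can be taken over any prescribed dense open subset of $X$. ∎

**Proof of Theorem A.** If $\kappa=0$, then $V=X\times T^n$ and there is nothing to prove. If $\kappa=1$, restrict the defining equation to a general curve in $X$ and apply Lemma 3.2.

Let $\kappa=2$, and let $M$ be the annihilator of the connected stabilizer of $V$. Then $V$ is the preimage of $\widetilde V_M$, which has finite stabilizer. It suffices to find a dense set of $z\in X$ with $(z,e^{z_M})\in\widetilde V_M$.

Suppose $\dim X_M=1$. Rotundity gives $\dim V_M\ge\operatorname{rk}M$, so Theorem B applies to $V_M$. The image of any dense open subset of $\widetilde V_M$ contains a dense open subset of $V_M$, and hence an exponential point.

Suppose $\dim X_M\ge2$. Cut $X$ by very general hyperplanes down to a surface $X_2$, which maps generically finitely to its image in $X_M$. Take a component $V'$ of $\widetilde V_M|_{X_2}$ dominating $X_2$. Let $V''$ be the closure of its image under $(z_M,w_M)$.

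Freeness and finiteness of the stabilizer involve only countably many characters and subtori, so they pass to $V''$. Its base is a surface, and its general fibres have codimension two. So Proposition 6.1 applies to $V''$.

Over a dense open subset of that surface, $V'\to V''$ is finite and surjective. The solutions therefore lift to a set with dense projection in $X_2$. We can choose $X_2$ not contained in any given proper closed subset of $X$, so the theorem follows. ∎
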